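# Packing Rainbow Spanning Trees and Common Bases: A Constant Integrality Gap

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many edge-disjoint rainbow spanning trees an arbitrary edge-coloured graph contains. This is a central case of packing common bases of two matroids. The fractional version of the problem is solved by matroid intersection, but no constant bound on its integrality gap was known.

We prove that the gap is at most 6. This gives a rainbow version of the Nash-Williams–Tutte theorem and a polynomial-time constant-factor estimate of the packing number. The bound holds for any two matroids that are graphic, cographic or strongly base orderable.

It follows from an exact splitting theorem. If the ground set is a disjoint union of $2h$ bases in each matroid and $h\ge3$, then it has two halves that are each a union of $h$ bases in both matroids. We use a determinant identity in characteristic 3 to reduce this to a statement about one graph at a time, which we prove by induction.

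## 1 Introduction

Let $G=(V,E)$ be a multigraph whose edges are coloured, not necessarily properly. A set of edges is *rainbow* if its colours are distinct. Matroid intersection decides whether $G$ has one rainbow spanning tree. Without colours, the theorem of Nash-Williams and Tutte decides whether $G$ has $k$ edge-disjoint spanning trees [21]. The combination is much harder: it is NP-complete to decide whether there are two edge-disjoint rainbow spanning trees [9]; see also [18]. One can therefore only hope for an approximate min-max relation.

Rainbow spanning trees are the common bases of two matroids. For matroids $M_1,M_2$ on $E$ of the same positive rank, let $\nu$ be the maximum number of disjoint common bases. Let
$$\nu^*=\max\Big\{\sum_B\lambda_B \;:\; \lambda\ge0,\ \sum_{B\ni e}\lambda_B\le1\ \text{ for all } e\in E\Big\},$$
where $B$ ranges over the common bases. Computing $\nu$ is intractable in general [10], and the conjectures of Rota and Woodall are both special cases of this packing problem.

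Previous work falls into three groups.

1. *Special structure.* Davies and McDiarmid [12] solved the problem for two strongly base orderable matroids. Graphic matroids are not in this class in general. Constant-factor results are known for strong spanning subdigraphs [7], and Rota's conjecture is known asymptotically [19].
2. *Special host graphs.* Large complete graphs with a 1-factorization decompose into rainbow spanning trees [14]. Carraher, Hartke and Horn [11] treat colourings of complete graphs with bounded colour classes, and Horn and Nelsen [17] treat graphs with a spectral gap. The last two results lose a factor of order $\log|V|$.
3. *Relaxations.* Constant factors are known for covering by common independent sets [1, 2, 6] and for packing common spanning sets [1, 8]. These do not produce common bases. A common independent set need not extend to one, and a common spanning set need not contain one.

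For arbitrary edge-coloured graphs it has, to our knowledge, been open whether $\nu^*/\nu$ is bounded. It was not even known whether some constant value of $\nu^*$ forces two disjoint rainbow spanning trees. Our first result answers both questions.

For a partition $\mathcal P$ of $V$, let $e_c(\mathcal P)$ be the number of edges of colour $c$ that join different parts.

**Theorem 1.** *Let $G$ be an edge-coloured multigraph with at least two vertices, and let $k$ be a positive integer. If*
$$\sum_c\min\{k,e_c(\mathcal P)\}\ \ge\ k\,(|\mathcal P|-1)\qquad\text{for every partition $\mathcal P$ of $V$,}\tag{1}$$
*then $G$ has more than $k/6$ edge-disjoint rainbow spanning trees.*

Condition (1) is necessary for $k$ such trees: each tree has at least $|\mathcal P|-1$ edges between the parts and at most one edge of each colour.

The theorem extends to a larger class of matroids. A matroid is *strongly base orderable* if any two bases $B,B'$ admit a bijection $\pi:B\to B'$ such that $(B\setminus X)\cup\pi(X)$ is a base for every $X\subseteq B$. Partition, laminar and transversal matroids and gammoids are examples [21]. Let $\mathcal C$ be the class of direct sums of graphic, cographic and strongly base orderable matroids.

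**Theorem 2.** *If $M_1,M_2\in\mathcal C$ have a common base, then $\nu\le\nu^*<6\nu$.*

We obtain Theorem 2 from a statement that loses nothing. A *$k$-fold base* of a matroid is a disjoint union of $k$ bases. A *common $k$-fold base* is a $k$-fold base of both matroids, where the two partitions into bases may differ.

**Theorem 3.** *Let $M_1,M_2\in\mathcal C$ and $h\ge3$. Every common $2h$-fold base is the disjoint union of two common $h$-fold bases.*

Some lower bound on $h$ is needed. Colour $K_4$ by its three perfect matchings. Its rainbow spanning trees are the four stars, and any two of them share an edge. So Theorem 3 fails for $h=1$. This example has $\nu^*=2$ and $\nu=1$.

We record two consequences.

**Corollary 4.** *For $M_1,M_2\in\mathcal C$ with a common base, one can compute in polynomial time an integer $k$ with $\nu\le k<6\nu$.*

Here $k=\lfloor\nu^*\rfloor$, which matroid intersection computes by Lemma 7 below. By [9], no factor below 2 is possible unless P = NP. The corollary estimates the value only. Our proof does not give a polynomial-time algorithm that finds the bases.

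**Corollary 5.** *If a multigraph has $k$ edge-disjoint spanning trees and every colour appears on at most $k$ edges, then it has more than $k/6$ edge-disjoint rainbow spanning trees.*

Indeed, the left side of (1) then counts all edges between the parts.

### 1.1 Applications

We give three further uses of our results.

First, let $U$ be a stable set of vertices with degree bounds $b(u)$. Suppose that $G$ has $k$ edge-disjoint spanning trees that respect these bounds on average. Delete all other edges. Colour the edges at each $u\in U$ with $b(u)$ private colours, each used at most $k$ times, and give every remaining edge its own colour. Corollary 5 yields more than $k/6$ edge-disjoint spanning trees that each respect all the bounds exactly.

Second, consider two graphs on the same edge set, each with $k$ disjoint spanning trees that partition this set. Theorem 2 yields more than $k/6$ disjoint sets that are spanning trees in both graphs.

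Third, a graph is *$\mathbb Z_3$-connected* if, for every $b:V\to\mathbb Z_3$ with sum zero, some orientation has out-degree minus in-degree congruent to $b(v)$ at every vertex $v$. Han, Lai and Li [16] showed that four disjoint spanning trees force this property. We show in Appendix C that $2h$ disjoint spanning trees, for $h\ge3$, force $h$ edge-disjoint $\mathbb Z_3$-connected spanning subgraphs. This is best possible.

### 1.2 Techniques

For two partition matroids, Theorem 3 is proved by pairing the elements of each class and colouring the resulting even cycles alternately. We know of no such pairing for graphic matroids, so we replace the parity argument by an algebraic one.

We attach to each $r\times2r$ matrix $A$ over $\mathbb F_3$ a number $H(A)$. Up to a sign, it is the permanent of $A$ with every row doubled. An identity of Glynn [15] shows that a signed count of the partitions of the columns into two common bases of $A$ and $B$ equals $\pm H(A)H(B)$ modulo 3. So the two matroids can be treated separately.

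The number $H$ can vanish. It does so for $K_4$. Our main step shows that this obstruction disappears once we may first distribute the edges among at least three parts.

We prove this by splitting off a vertex of small degree, as in the constructive characterization of unions of spanning trees [13]. Putting the vertex back is an allocation problem in which the parts compete for its edges. All but one of the parts can be served greedily. The last one is served by an exchange argument that needs two other parts.

Several ingredients are not new. Coefficients such as $H$ go back to Alon and Tarsi [5] and to Alon, Linial and Meshulam [4]. They were used by Yu [22] for additive bases over $\mathbb F_3$. Determinant identities were applied to Rota's conjecture by Onn [20] and Glynn [15]. Our contribution is the exact decomposition in Theorem 6 and its use for packing.

### 1.3 Definitions and notation

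Graphs may have parallel edges. We write $S+e$ and $S-e$ for $S\cup\{e\}$ and $S\setminus\{e\}$. We refer to [21] for matroid theory.

Let $A$ be an $r\times2r$ matrix over $\mathbb F_3$. We view column $e$ as the linear form $\ell_e=\sum_iA_{ie}t_i$. For a polynomial $P$, let $\langle P\rangle$ be the coefficient of $t_1^2\cdots t_r^2$ in $P$. Define
$$H(A)=\Big\langle\prod_e\ell_e\Big\rangle ,$$
and call $A$ *ordinary* if $H(A)\ne0$. For $r=0$ we have $H(A)=1$. A block-diagonal matrix with ordinary blocks is ordinary.

For a connected loopless graph with a root vertex $\rho$, take a variable $t_u$ for each vertex $u\ne\rho$, and put $t_\rho=0$. An edge $e=uw$, oriented arbitrarily, has the form $\ell_e=t_u-t_w$. These forms represent the graphic matroid, whose rank is $r=|V|-1$.

For a set $S$ of $2r$ edges, we write $H(S)=\langle\prod_{e\in S}\ell_e\rangle$. The orientation affects only its sign. An *ordinary partition* is a partition of $E$ into sets $S$ of size $2r$ with $H(S)\ne0$.

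## 2 From packing to ordinary partitions

In this section we derive Theorems 1, 2 and 3 from the following theorem, which we prove in Section 3.

**Theorem 6.** *Let $h\ge3$, and let $G$ be a rooted graph that is the union of $2h$ edge-disjoint spanning trees. Then $G$ has an ordinary partition into $h$ parts.*

### 2.1 From splitting to packing

The next lemma is standard. Its proof is in Appendix A.

**Lemma 7.** *Let $k$ be a positive integer. Two matroids have a common $k$-fold base if and only if $\nu^*\ge k$. Every common $k$-fold base contains a common base.*

*Proof of Theorem 2, given Theorem 3.* Clearly $1\le\nu\le\nu^*$, so we may assume $\nu^*\ge3$. Choose the integer $L\ge0$ with $3\cdot2^L\le\nu^*<6\cdot2^L$.

By Lemma 7 there is a common $(3\cdot2^L)$-fold base. After $L$ rounds of halving by Theorem 3, we have $2^L$ disjoint common 3-fold bases. Each contains a common base. Hence $\nu\ge2^L>\nu^*/6$. ∎

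*Proof of Theorem 1, given Theorem 2.* Let $n=|V|$, and let $M_1$ be the graphic matroid. Let the independent sets of $M_2$ be the rainbow sets of size at most $n-1$.

The matroid $M_2$ is strongly base orderable. Given two bases, match the edges that have equal colours, and match the others arbitrarily.

Condition (1) gives a $k$-fold base $X$ of $M_1$ that uses each colour at most $k$ times (Lemma 15 in Appendix A). List the $k(n-1)$ edges of $X$ colour by colour, and deal them cyclically into $k$ sets. These sets are rainbow and have size $n-1$, so $X$ is a common $k$-fold base. By Lemma 7 and Theorem 2, $\nu>\nu^*/6\ge k/6$. ∎

### 2.2 Two ordinary matrices

The following is the case $p=3$ of Glynn's identity [15]. We include a proof.

**Lemma 8.** *Let $C$ be an $r\times r$ matrix over a field of characteristic 3, and let $\lambda_i=\sum_jC_{ij}t_j$. Then $\langle\lambda_1^2\cdots\lambda_r^2\rangle=\det(C)^2$.*

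*Proof.* Both sides are unchanged when two rows are swapped. Both are multiplied by $c^2$ when a row is multiplied by $c$.

Adding a multiple of $\lambda_j$ to $\lambda_i$ changes the product by a multiple of $\lambda_j^3=\sum_lC_{jl}^3t_l^3$. Such a multiple contributes nothing to $\langle\cdot\rangle$, so again both sides are unchanged.

The two sides agree on the identity matrix and on matrices with a zero row. Gaussian elimination completes the proof. ∎

**Lemma 9.** *Let $A$ and $B$ be ordinary $r\times2r$ matrices with columns indexed by $E$. Then there is a set $Y\subseteq E$ such that $Y$ and $E\setminus Y$ are column bases of both matrices.*

*Proof.* Take an indeterminate $x_e$ for each $e\in E$. Apply Lemma 8 to $C=A\,\mathrm{diag}(x)\,B^{\mathsf T}$ over the field $\mathbb F_3(x)$. If $\ell_e$ denotes the linear form of column $e$ of $B$, then
$$\lambda_i=\sum_ex_eA_{ie}\,\ell_e .$$

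We extract the coefficient of $\prod_ex_e$ from $\prod_i\lambda_i^2$. Each term assigns the elements of $E$ bijectively to the $2r$ factors. Each map $\varphi:E\to\{1,\dots,r\}$ whose fibres all have size two arises from $2^r$ such assignments. So the coefficient is
$$2^r\Big(\sum_\varphi\prod_eA_{\varphi(e),e}\Big)\prod_e\ell_e=2^rH(A)\prod_e\ell_e .$$
Hence the coefficient of $\prod_ex_e$ in $\det(C)^2$ is $2^rH(A)H(B)$.

By the Cauchy–Binet formula, $\det C=\sum_{|Y|=r}\det A_Y\det B_Y\prod_{e\in Y}x_e$. Therefore
$$\sum_{|Y|=r}\det A_Y\,\det B_Y\,\det A_{E\setminus Y}\,\det B_{E\setminus Y}=2^rH(A)H(B)\ne0 .$$
Any nonzero term of this sum gives the required set. ∎

### 2.3 The splitting theorem

**Lemma 10.** *Let $M\in\mathcal C$ have rank $r$, let $h\ge3$, and suppose that its ground set $E$ is a $2h$-fold base. Then there is an ordinary $hr\times2hr$ matrix, with columns indexed by $E$, all of whose column bases are $h$-fold bases of $M$.*

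*Proof.* It suffices to find a partition $E=S_1\cup\dots\cup S_h$ and ordinary $r\times2r$ matrices $A_i$, with columns indexed by $S_i$, whose column bases are bases of $M$. The block-diagonal matrix with blocks $A_1,\dots,A_h$ is then as required.

If $M$ is a direct sum, the ground set of each summand is a $2h$-fold base of that summand. We treat the summands separately and combine their $i$-th matrices block-diagonally. Three cases remain.

- *$M$ is graphic.* Represent $M$ by a connected graph, and apply Theorem 6.
- *$M$ is strongly base orderable.* Partition $E$ into bases $B_1,\dots,B_{2h}$, and put $S_i=B_{2i-1}\cup B_{2i}$. Let $\pi:B_{2i-1}\to B_{2i}$ be the bijection from the definition. Index the variables by $B_{2i-1}$, and give both $e$ and $\pi(e)$ the form $t_e$. Then $H(A_i)=1$. A column basis contains one element from each pair $\{e,\pi(e)\}$, so it is a base of $M$.
- *$M$ is cographic.* This case follows from Theorem 6 by duality; see Appendix B. ∎

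*Proof of Theorem 3.* Restrict both matroids to the common $2h$-fold base. This keeps them in $\mathcal C$. Lemma 10 gives ordinary matrices $A$ for $M_1$ and $B$ for $M_2$. The two sets provided by Lemma 9 are common $h$-fold bases. ∎

## 3 Ordinary partitions of graphs

We now prove Theorem 6. We first remove a vertex and prepare the partition of the smaller graph. We then solve the allocation problem that puts the vertex back.

### 3.1 Removing a vertex

The first lemma is known; see [13]. To *split off* two edges $vu$ and $vw$ means to replace them by a new edge $uw$.

**Lemma 11.** *Let $G$ be the union of $k$ edge-disjoint spanning trees, and let $v$ have degree $k+j$ with $0\le j\le k$. One can split off $j$ disjoint pairs of edges at $v$, and then delete $v$, so that the resulting graph is the union of $k$ edge-disjoint spanning trees.*

*Proof.* Choose the partition into trees so that as many trees as possible have degree at least two at $v$. Suppose that some tree $T$ has degree at least three at $v$. Since $v$ has degree at most $2k$, it is a leaf of another tree $T'$. Let $w$ be its neighbour in $T'$.

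Choose an edge $e=vu$ of $T$ such that the component $K$ of $T-v$ containing $u$ does not contain $w$. The path from $u$ to $w$ in $T'-v$ has an edge $f$ with exactly one end in $K$. Then $T-e+f$ and $T'-f+e$ are spanning trees, and both have degree at least two at $v$. This contradicts our choice.

So $j$ trees have degree two at $v$, and the others have degree one. Split off the two edges at $v$ in each tree of the first kind, and delete $v$. ∎

The new edges may be spread unevenly over an ordinary partition. We correct this using an exchange identity.

**Lemma 12.** *If $X$ and $Y$ are disjoint edge sets of sizes $2r-1$ and $2r+1$, then*
$$\sum_{e\in Y}H(X+e)\,H(Y-e)=0 .$$

*Proof.* In characteristic 3, we have $\langle\partial P/\partial t_u\rangle=0$ for every polynomial $P$ and every variable $t_u$. Apply this to $P=\prod_{e\in Y}\ell_e$. By the product rule, the linear form $\sum_{e\in Y}H(Y-e)\,\ell_e$ has coefficient zero at every $t_u$, so it is zero. Multiply it by $\prod_{f\in X}\ell_f$ and apply $\langle\cdot\rangle$. ∎

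**Lemma 13.** *Suppose that a rooted graph has an ordinary partition into $h$ parts, and let $J$ be a set of at most $2h$ edges. Then it has an ordinary partition into $h$ parts in which each part contains at most two edges of $J$.*

*Proof.* Write $m_i=|S_i\cap J|$. Choose an ordinary partition $S_1,\dots,S_h$ that minimizes $\sum_i\max\{0,m_i-2\}$. Suppose that $m_1\ge3$. Since $|J|\le2h$, we may assume that $m_2\le1$.

Put $O_i=S_i\setminus J$ and $J_0=J\cap(S_1\cup S_2)$. For $K\subseteq J_0$ with $|K|=m_2$, define
$$\omega(K)=H\big(O_1\cup(J_0\setminus K)\big)\,H(O_2\cup K).$$
Then $\omega(J\cap S_2)\ne0$.

Let $L\subseteq J_0$ have size $m_2+1$. Apply Lemma 12 to $X=O_1\cup(J_0\setminus L)$ and $Y=O_2\cup L$. A nonzero term with $e\in O_2$ would give an ordinary partition with counts $m_1-1$ and $m_2+1\le2$, contrary to minimality. So these terms vanish, and
$$\sum_{e\in L}\omega(L-e)=0 .$$

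If $m_2=0$, this says that $\omega(\emptyset)=0$. If $m_2=1$, it says that $\omega(\{e\})+\omega(\{f\})=0$ for all distinct $e,f\in J_0$. Since $|J_0|\ge3$, this forces $\omega$ to vanish everywhere. Both cases contradict $\omega(J\cap S_2)\ne0$. ∎

### 3.2 An allocation lemma

Consider a set $\Omega$ of items and $h$ players. Player $i$ has a *degree* $m_i\in\{0,1,2\}$ and a function $\Lambda_i$ from the $m_i$-subsets of $\Omega$ to $\mathbb F_3$. A *bundle* for player $i$ is a set $S$ of $m_i+2$ items. Its value is
$$g_i(S)=\sum_{T\subseteq S,\ |T|=m_i}\Lambda_i(T),$$
and it *satisfies* the player if $g_i(S)\ne0$.

A *witness* for player $i$ is a family of $m_i$ disjoint ordered pairs of items such that
$$\sum_T\mathrm{sgn}(T)\,\Lambda_i(T)\ne0 .\tag{2}$$
Here $T$ ranges over the *transversals* of the family, that is, the sets with one item from each pair. The sign is $-1$ raised to the number of second entries in $T$. For degree zero, (2) says that $\Lambda_i(\emptyset)\ne0$. For degree one, it says that $\Lambda_i$ differs on the two items of the pair.

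We use two facts.

**(F1)** If $C$ consists of two items outside a witness for player $i$, then $T\cup C$ satisfies player $i$ for some transversal $T$ of that witness.

Indeed, expand $\sum_T\mathrm{sgn}(T)\,g_i(T\cup C)$. An $m_i$-subset that is not a transversal misses one of the pairs, so its contributions cancel. What remains is the left side of (2).

**(F2)** If $S$ is a bundle for player $i$ and $w\notin S$, then
$$g_i(S)+\sum_{x\in S}g_i(S-x+w)=0 .$$

Indeed, each $m_i$-subset of $S+w$ is counted exactly three times.

**Lemma 14.** *Let $h\ge3$ and $|\Omega|=\sum_i(m_i+2)$. Suppose that some player has degree less than two, and that the players have witnesses on pairwise disjoint sets of items. Then $\Omega$ can be partitioned into bundles that satisfy all players.*

*Proof.* Let $z$ be a player of minimum degree. If $m_z=1$, write $\alpha(x)=\Lambda_z(\{x\})$ for $x\in\Omega$.

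*Serving the other players.* We give satisfying bundles to the players other than $z$, one at a time. We maintain that the unserved players have disjoint witnesses among the unassigned items.

Call an unassigned item *free* if it lies in none of these witnesses. The number of free items is the sum of $2-m_i$ over the unserved players. It is positive, because $z$ is unserved.

Let $i\ne z$ be unserved. If there are at least two free items, serve $i$ by (F1).

Otherwise there is exactly one free item, so $m_z=1$ and $m_i=2$. Let $Q$ consist of the free item, the two items $a,b$ of the witness for $z$, and the four items of the witness for $i$. Then $|Q|=7$ and $\alpha(a)\ne\alpha(b)$. We claim that some $S\subseteq Q$ satisfies $i$ while $\alpha$ is not constant on $Q\setminus S$.

Suppose not. Apply (F1) with $C$ consisting of $b$ and the free item. This gives a satisfying bundle $S\subseteq Q-a$, so all three items of $Q\setminus S$ have value $\alpha(a)$. By (F2), $S-x+a$ also satisfies $i$ for some $x\in S$. Its complement in $Q$ contains $x$ and two items of value $\alpha(a)$, so $\alpha(x)=\alpha(a)$.

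Thus at least four items of $Q$ have value $\alpha(a)$. By symmetry, at least four have value $\alpha(b)$. This contradicts $|Q|=7$ and proves the claim. We give $S$ to player $i$ and choose a new witness for $z$ inside $Q\setminus S$.

*Serving the last player.* Give the remaining $m_z+2$ items to $z$. They contain a witness for $z$. If $m_z=0$, then $z$ is satisfied, so assume $m_z=1$.

Now $z$ holds three items on which $\alpha$ is not constant, and $g_z$ is the sum of their values. Either $z$ is satisfied, or the three values are $0,1,2$. Call a partition into bundles *critical* if it satisfies all players other than $z$ and the items of $z$ have values $0,1,2$.

Suppose that no partition satisfies all players. Then a critical partition exists. Consider any critical partition, a player $i\ne z$ with bundle $S_i$, and an item $w$ held by $z$.

By (F2), $S_i-x+w$ satisfies $i$ for some $x\in S_i$. Every such $x$ has $\alpha(x)=\alpha(w)$, since otherwise exchanging $x$ and $w$ would satisfy $z$ as well. This has two consequences.

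- (a) The bundle $S_i$ contains items of all three values. Since $|S_i|\le4$, at least two values occur in $S_i$ exactly once.
- (b) If $x$ is the only item of $S_i$ with value $\alpha(w)$, then $g_i(S_i-x+w)=-g_i(S_i)$ by (F2). In particular, exchanging $x$ and $w$ gives another critical partition.

Since $h\ge3$, there are two distinct players $i,i'\ne z$. By (a), some value occurs exactly once in each of the bundles of $i$, $i'$ and $z$. Let $w_1,w_2,w_3$ be the three items of this value in those bundles.

By (b), player $z$ can exchange its item of this value with $i$ or with $i'$, and the partition stays critical. These two exchanges generate all permutations of the three items. So all six placements of $w_1,w_2,w_3$ give critical partitions.

Let $\gamma_s\ne0$ be the value of the bundle of player $i$ when it holds $w_s$. For $s\ne s'$, apply (b) to the placement in which $i$ holds $w_s$ and $z$ holds $w_{s'}$. This gives $\gamma_{s'}=-\gamma_s$. Hence
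$$\gamma_1=-\gamma_2=\gamma_3=-\gamma_1 ,$$
so $\gamma_1=0$, a contradiction. ∎

### 3.3 Putting the vertex back

*Proof of Theorem 6.* We use induction on $|V|$. If $|V|=1$, all parts are empty and the claim holds.

Let $r=|V|-1\ge1$. The degrees of $G$ sum to $4hr$, and every vertex has degree at least $2h$. So some vertex $v$ other than the root has degree $2h+j$ with $0\le j<2h$.

Apply Lemma 11 at $v$. Let $G'$ be the resulting graph, with the same root, and let $J$ be its set of $j$ new edges. By induction and Lemma 13, $G'$ has an ordinary partition $S'_1,\dots,S'_h$ with $m_i:=|S'_i\cap J|\le2$ for all $i$. Put $O_i=S_i'\setminus J$.

We set up an instance of Lemma 14. The items $\Omega$ are the edges of $G$ at $v$. Then $|\Omega|=2h+j=\sum_i(m_i+2)$. Since $j<2h$, some $m_i$ is less than two.

Orient each $a\in\Omega$ so that $\ell_a=t_v+x_a$, where $x_a$ is a linear form in the variables of $G'$. The new edge created from a pair $(a,b)$ then has the form $x_a-x_b$, for a suitable orientation. For $T\subseteq\Omega$ with $|T|=m_i$, define
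$$\Lambda_i(T)=\Big\langle\prod_{e\in O_i}\ell_e\prod_{a\in T}x_a\Big\rangle_{G'} ,$$
where the coefficient is taken in the variables of $G'$.

Consider the $m_i$ pairs from which the edges of $S'_i\cap J$ were created. Expanding their forms $x_a-x_b$ shows that the left side of (2) for these pairs equals $H(S_i')$, computed in $G'$. This is nonzero, so the pairs are a witness for player $i$. The witnesses of different players are disjoint.

Lemma 14 therefore gives a partition of $\Omega$ into satisfying bundles $D_1,\dots,D_h$. Put $S_i=O_i\cup D_i$. These sets partition $E$, and each has size $2(r-1)-m_i+(m_i+2)=2r$.

The forms of $O_i$ do not involve $t_v$. The coefficient of $t_v^2$ in $\prod_{a\in D_i}(t_v+x_a)$ is
$$\sum_{T\subseteq D_i,\ |T|=m_i}\ \prod_{a\in T}x_a .$$
Hence $H(S_i)=g_i(D_i)\ne0$ for every $i$. ∎

## 4 Final remarks

We have shown that packing rainbow spanning trees, and more generally packing common bases of two matroids in $\mathcal C$, has an integrality gap between 2 and 6. We do not know its exact value. Proving Theorem 3 for $h=2$ would lower the upper bound to 4.

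Our proof is not efficient, because it compares permanents and selects a nonzero term from an exponentially large sum. Finding $\Omega(\nu^*)$ disjoint rainbow spanning trees in polynomial time remains open.

We also do not settle the problem for arbitrary matroids. The argument of Section 2 applies to any class of matroids that is closed under restriction and satisfies the conclusion of Lemma 10. Regular matroids are a natural next case.

## Appendix A: The fractional relaxation

We use three classical facts [21, Chapters 41 and 42].

- *Matroid union.* The unions of $k$ independent sets of a matroid $M$ with rank function $r$ form a matroid $M^k$. Its rank function is $r^k(S)=\min_{T\subseteq S}\big(|S\setminus T|+k\,r(T)\big)$.
- *Matroid intersection.* The largest common independent set of two matroids has size $\min_S\big(r_1(S)+r_2(E\setminus S)\big)$.
- *The intersection polytope.* A nonnegative vector that satisfies the rank inequalities of two matroids is a convex combination of common independent sets.

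*Proof of Lemma 7.* Let the matroids have rank functions $r_1,r_2$ and common rank $q$.

Suppose that $\nu^*\ge k$. Scale a fractional packing to total weight $k$, and put $y=\sum_B\lambda_B\mathbf 1_B$. Then $y(E)=kq$, and
$$y(S)\le|S\setminus T|+k\,r_i(T)\qquad\text{for all }T\subseteq S\text{ and }i=1,2 .$$
So $y$ satisfies the rank inequalities of $M_1^k$ and $M_2^k$. These two matroids therefore have a common independent set of size $kq$. Such a set is a common $k$-fold base.

Conversely, let $X$ be a common $k$-fold base. The vector $\mathbf 1_X/k$ satisfies the rank inequalities of $M_1$ and $M_2$ and has coordinate sum $q$. It is thus a convex combination of common bases contained in $X$. Multiplying the coefficients by $k$ gives a fractional packing of value $k$. ∎

**Lemma 15.** *Under condition (1), the graphic matroid has a $k$-fold base that uses each colour at most $k$ times.*

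*Proof.* Let $n=|V|$, and let $M$ be the graphic matroid, with rank function $r$. Let $N$ be the partition matroid that allows at most $k$ edges of each colour.

For $T\subseteq S\subseteq E$, let $\mathcal P$ be the partition of $V$ into the components of $(V,T)$. Then
$$|S\setminus T|+k\,r(T)+r_N(E\setminus S)\ \ge\ k\,r(T)+r_N(E\setminus T)\ \ge\ k(n-|\mathcal P|)+\sum_c\min\{k,e_c(\mathcal P)\}.$$
By (1), the right side is at least $k(n-1)$. Hence $M^k$ and $N$ have a common independent set of size $k(n-1)$. ∎

## Appendix B: Cographic matroids

We first note that $H$ is unchanged by an invertible change of variables over $\mathbb F_3$. The sum $\sum_{t\in\mathbb F_3}t^a$ equals $-1$ if $a$ is positive and even, and equals $0$ otherwise. So every homogeneous polynomial $P$ of degree $2r$ in $r$ variables satisfies
$$\langle P\rangle=(-1)^r\sum_{t\in\mathbb F_3^r}P(t),$$
and the right side does not depend on the coordinates. In particular, an ordinary matrix has full row rank, since otherwise one could change variables so that some variable does not occur.

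*Proof of Lemma 10 for cographic $M$.* Let $M$ be the dual of the graphic matroid $M(G)$, where $G$ is connected and $M(G)$ has rank $q$. Thus $r=|E|-q$.

The complements of the $2h$ disjoint bases of $M$ are spanning trees of $G$. Together they use each edge exactly $2h-1$ times. So the graph with $2h-1$ parallel copies of each edge of $G$ is a union of $2h$ disjoint spanning trees. By Theorem 6, it has an ordinary partition into $h$ parts.

No part contains three copies of an edge, because a multiple of the cube of a linear form contributes nothing to $\langle\cdot\rangle$. Hence each edge has one copy in exactly one part and two copies in every other part. Let $S_i$ be the set of edges with one copy in part $i$, and put $D_i=E\setminus S_i$. The sets $S_i$ partition $E$, and
$$\Big\langle\prod_{e\in D_i}\ell_e^2\prod_{e\in S_i}\ell_e\Big\rangle\ne0 .\tag{3}$$
Counting the edges in part $i$ gives $2|D_i|+|S_i|=2q$. It follows that $|S_i|=2r$ and $|D_i|=q-r$.

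The forms $\ell_e$ with $e\in D_i$ are linearly independent. Otherwise, expressing one of them in terms of the others would write the product in (3) as a sum of multiples of cubes.

Change variables so that these forms are $t_1,\dots,t_{q-r}$. Set these variables to zero in the forms of $S_i$. The resulting $r\times2r$ matrix represents $M(G)/D_i$, and it is ordinary by (3).

After row operations and a reordering of the columns, this matrix is $[\,I\mid C\,]$. Its value of $H$ is the permanent of $C$. The matrix $A_i=[\,-C^{\mathsf T}\mid I\,]$ has $H(A_i)=(-1)^r\operatorname{per}C\ne0$. It represents the dual of $M(G)/D_i$, which is the restriction of $M$ to $S_i$. Its column bases have size $r$, so they are bases of $M$. ∎

## Appendix C: Packing $\mathbb Z_3$-connected subgraphs

**Corollary 16.** *For $h\ge3$, every graph with $2h$ edge-disjoint spanning trees has $h$ edge-disjoint $\mathbb Z_3$-connected spanning subgraphs.*

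*Proof.* Apply Theorem 6 to the union of the trees. Let $S$ be one of the parts, and let $A$ be its $r\times2r$ matrix. Given $b:V\to\mathbb F_3$ with sum zero, consider
$$Q(x)=\prod_{u\ne\rho}\Big(1-\big((Ax)_u-b(u)\big)^2\Big).$$
This polynomial has degree at most $2r=|S|$. As in the proof of Lemma 9, the coefficient of $\prod_{e\in S}x_e$ in $Q$ is $(-2)^rH(S)\ne0$.

By the Combinatorial Nullstellensatz [3], a polynomial of degree $N$ in $N$ variables in which the product of all variables has a nonzero coefficient does not vanish on all of $\{1,-1\}^N$. So $Q(x)\ne0$ for some $x\in\{1,-1\}^S$. This means that $(Ax)_u=b(u)$ for all $u\ne\rho$.

Reverse the edges with $x_e=-1$. The resulting orientation meets the requirement at every vertex other than the root. It also does so at the root, because $b$ sums to zero. ∎

The number $h$ cannot be increased. Take a tree with at least one edge and replace every edge by $2h$ parallel edges. A $\mathbb Z_3$-connected spanning subgraph is connected and has no bridge, so it uses at least two edges from each parallel class.
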